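\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\SE}{\mathcal{E}}
\newcommand{\SF}{\mathcal{F}}
\newcommand{\SN}{\mathcal{N}}
\newcommand{\SO}{\mathcal{O}}
\newcommand{\SP}{\mathcal{P}}
\newcommand{\SU}{\mathcal{U}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
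\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{construction}[proposition]{Construction}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Limits of principal bundles]
{Asymptotic irreducibility of the moduli of principal bundles on threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
G\'omez and Sols made the moduli space of principal $G$-bundles on a
projective variety compact by adding principal sheaves, whose underlying
bundles are defined only outside codimension two. We study which of these
rational bundles are limits of bundles defined everywhere. On an arbitrary
smooth projective threefold, and for an arbitrary connected reductive group,
we prove that every generically trivial rational bundle is such a limit.

If $G$ is simple and simply connected, any bounded collection of
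slope-stable generically trivial rational bundles is obtained from a single
irreducible component of the moduli space of stable bundles, with second
Chern class $\gamma+kH^2$, for every large $k$. This is a counterpart in
dimension three of the irreducibility theorem of Gieseker--Li and O'Grady.
It also yields the analogue of Taubes' existence theorem. The density and
irreducibility results hold up to dimension $r$ for $\SL(r)$ and up to
dimension $2m+1$ for $\Sp(2m)$.
\end{abstract}

\maketitle

\section*{Introduction}

Fix a smooth complex projective variety $X$ of dimension $n\geq 2$, a very
ample divisor $H$ on it, and a connected reductive group $G$. Stable principal
$G$-bundles on $X$ can degenerate, and G\'omez and Sols \cite{G-S} constructed
a projective moduli space $\fM^\tau_G$ in which all the limits exist (another
construction is due to Schmitt \cite{Sch}). Its points are given by principal
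sheaves. Such a sheaf consists of a $G$-bundle defined outside a set of
codimension at least two, together with a torsion free extension of the adjoint
bundle. The construction leaves two questions open. Which of the new objects
are limits of bundles? And how are the irreducible components related to each
other?

For vector bundles on a surface the answers are known asymptotically. Stable
bundles exist for all large $c_2$ \cite{Ta1,Ma}. A given stable bundle becomes
a limit of bundles once it is modified at enough points \cite{Ar}. The moduli
space is irreducible when $c_2$ is large \cite{G-L,OG}. In dimension three the
last statement is false, since Ein \cite{Ei} showed that the number of
components is unbounded already for rank two on $\PP^3$. Moreover, a principal
sheaf on a threefold has in general essential singularities, across which its
underlying bundle does not extend.

We show that both questions nevertheless have a simple asymptotic answer in
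dimension three, for all groups and all threefolds, provided that one compares
the underlying rational bundles. The precise statements need two definitions.
An open subset of $X$ is \textit{big} if its complement has codimension at
least two.

\begin{definition}
A \textit{rational bundle} is a principal $G$-bundle on a big open subset of
$X$. Two of them are identified if they are isomorphic on a big open subset.
A rational bundle is \textit{generically trivial} if it has a section over
a non-empty Zariski open set.

A \textit{family} of rational bundles over an irreducible variety $S$ is a
principal $G$-bundle $\SP$ on an open set $\SU\subset X\times S$ all of whose
fibers $\SU_z$, $z\in S$, are big. Its \textit{members} are the restrictions
$\SP_z$. We say that $\SP_z$ \textit{is a bundle on $X$} if $\SU_z=X$.
\end{definition}

Generic triviality is automatic for $\GL(r)$, $\SL(r)$ and $\Sp(2m)$. It is
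automatic for every $G$ if $X$ contains $\Aff^n$ as an open set (remark
\ref{affine}).

\begin{definition}
For a simple Lie algebra put
$$
d=\begin{cases}
2m+1 & \text{in type $C_m$, $m\geq 1$ (including $A_1$ and $B_2$),}\\
r & \text{in type $A_{r-1}$, $r\geq 3$,}\\
3 & \text{in the other types.}
\end{cases}
$$
Let $d(G)$ be the minimum of these numbers over the simple ideals of the Lie
algebra of $G$, and $d(G)=\infty$ for a torus. Thus $d(G)\geq 3$ for all $G$.
\end{definition}

\begin{theorem}[Density]
\label{density}
Every generically trivial rational $G$-bundle $P$ is a member of a family,
parametrized by an open subset of an affine space, whose general member is
defined outside a closed set of codimension greater than $d(G)$.

In particular, if $n\leq d(G)$, and so on every threefold, $P$ is a limit of
principal bundles on $X$. If $P$ is slope-stable, these can be taken
slope-stable.
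\end{theorem}

When $G$ is simple and simply connected, $c_2\in H^4(X,\ZZ)$ denotes the
characteristic class which restricts to the second Chern class on the
subgroup $\SL(2)$ of a long root.

\begin{theorem}[Asymptotic irreducibility]
\label{irreducibility}
Let $G$ be simple and simply connected, and assume $n\leq d(G)$. Let $Q$ be a
generically trivial $G$-bundle on $X$. Consider finitely many families of
generically trivial rational bundles.

For every sufficiently large integer $k$ there is an irreducible component
$\fN$ of a moduli space $\fM^\tau_G$ such that
\begin{enumerate}
\item the general point of $\fN$ is a slope-stable bundle on $X$ with
$c_2=c_2(Q)+kH^2$,
\item every slope-stable member of every one of the given families is the
rational bundle underlying some point of $\fN$.
\end{enumerate}
\end{theorem}

Suppose for instance that $G=\SL(r)$ and $X$ is any threefold, or that
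$G=E_8$ and $X=\PP^3$. We can then take families covering a whole moduli space
$\fM^{\sigma}_G$. The slope-stable points of all its components, including the
components which contain no bundle, reappear in one component of the moduli
space of bundles with larger $c_2$. In the process only their torsion free
extensions change.

\begin{corollary}[Existence]
\label{existence}
Let $X$ be a threefold, $G$ simple and simply connected, and
$\gamma\in H^4(X,\ZZ)$. The following conditions are equivalent.
\begin{enumerate}
\item For all large $k$ there is a slope-stable, generically trivial
$G$-bundle on $X$ with $c_2=\gamma+kH^2$.
\item The class $\gamma$ is algebraic and, if $G$ is of type $C_m$, the number
$\gamma\cdot K_X$ is even.
\end{enumerate}
\end{corollary}

The proofs use no deformation theory, and this is why no positivity of $-K_X$
is needed. We change a bundle by regluing it with $\exp(w/st)$, where $s$ and
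$t$ are sections of line bundles and $w$ takes values in the closure of the
minimal nilpotent orbit. The result is again a bundle, except at the common
zeros of $s$, $t$ and $w$. Every generically trivial rational bundle is reached
by finitely many such operations, but with very special triples $(w,s,t)$. We
show that, after the numerator and the denominator are multiplied by a suitable
factor, each triple moves in an irreducible family to one with few common
zeros. This can be done compatibly for all the operations of the sequence.

There are three things that we do not prove. We say nothing about rational
bundles which are not generically trivial. We do not bound $k$. And for
$n>d(G)$ the approximating objects may still be singular, in codimension
greater than $d(G)$. Section \ref{secexamples} relates this last restriction to
the problem of bundles of small rank on $\PP^n$.

The ingredients have the following origins. For $\SL(2)$ the regluing is a form
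of Serre's construction, and when applied to the trivial bundle on $\PP^3$ it
gives the generalized null correlation bundles of \cite{Ei}. It plays the role
of Taubes' grafting of an instanton \cite{Ta1}, and we borrow that name. The
use of root subgroups to pass between bundles is familiar on curves (cf.\
\cite{D-S}). The closest earlier results known to us are those on surfaces and
four-manifolds: the ones quoted above, Taubes' stable connectedness \cite{Ta2},
Donaldson's approximation theorem \cite{Do}, and Balaji's existence theorem for
arbitrary $G$ \cite{Ba}. In higher dimension, Maruyama \cite{Ma} constructed
stable vector bundles of rank at least $n$, and particular boundary components
of instanton moduli spaces on $\PP^3$ are described in \cite{J-M-T}. Vector
bundles on threefolds with given Chern classes, without a stability condition,
were constructed by B\u anic\u a and Putinar \cite{B-P}, whose theorem is used in
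corollary \ref{existence}. See \cite{A-B-H} for the history of that problem.

\section*{Preliminaries}

\noindent\textbf{Notation.}
Let $K$ be the function field of $X$. For a prime divisor $D$ we write
$R_D\subset K$ for its valuation ring. We put $F(j)=F\otimes\SO_X(jH)$, omit
pullbacks from $X$, and write products of line bundles by juxtaposition. The Lie
algebra of $G$ is $\fg$, and $\ad P$ is the adjoint bundle of $P$. Since $G$ is
affine, an isomorphism between two $G$-bundles on a normal variety, given
outside codimension two, extends uniquely to the whole variety. We call this
Hartogs' property.

\begin{remark}
\label{affine}
Suppose that $X$ contains $\Aff^n$ as an open set, and let $P$ be a rational
bundle defined at a point $x\in\Aff^n$. The generic affine line through $x$
lies in the domain of $P$. A $G$-bundle on the affine line over a field of
characteristic zero comes from that field \cite{Rag-R}. Here the fiber at $x$
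is trivial, so $P$ is generically trivial.
\end{remark}

A \textit{frame} of a rational bundle $P$ is a section $\phi$ over $\Spec K$.
It identifies $\fg(K)$ with the rational sections of $\ad P$. A framed bundle
is trivial over each $\Spec R_D$. Indeed, the frame gives a generic reduction to
a Borel subgroup, which extends over $R_D$ by properness of the flag variety,
and torsors under a Borel subgroup are trivial over a local ring. Write a
section of $P$ over $R_D$ as $\phi g$, with $g\in G(K)$. The coset
$$
g_D(P)=g\,G(R_D)\;\in\; G(K)/G(R_D)
$$
is called the \textit{position} of $P$ at $D$. It is trivial for all but
finitely many $D$. Two framed rational bundles with the same positions are
isomorphic, because the generic isomorphism matching the frames extends in
codimension one.

Let $\fg_1$ be a simple ideal of $\fg$ and $e\in\fg_1$ a root vector of a long
root (if there is only one length, all roots are long). The orbit $\Ad(G)e$ is
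stable under scaling, and its closure is $\SN=\Ad(G)e\cup\{0\}$. A section of a
twist of an adjoint bundle by a line bundle is called \textit{minimal} if it
takes values in one of these cones $\SN$.

\begin{definition}
A \textit{long element} of $\fg(K)$ is an element $u=\Ad(g)(fe)$, with $e$ as
above, $g\in G(K)$ and $f\in K^*$. A \textit{move} is a pair $(D,u)$ formed by
a prime divisor and a long element. It acts on a collection of positions by
replacing $g_D$ with $\exp(u)g_D$ and leaving the others unchanged.
\end{definition}

\begin{lemma}
\label{moves}
Let $P$ be a framed rational bundle. There is a framed bundle $Q$ on $X$ such
that finitely many moves carry the positions of $Q$ to those of $P$. If $G$ is
simple and simply connected, every framed $Q$ has this property.
\end{lemma}

\begin{proof}
The exponentials of long elements generate a normal subgroup $\Gamma$ of
$G(K)$. For each simple factor of $G$, the group generated by the $K$-points of
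its root subgroups has only central proper normal subgroups \cite[\S4]{St}.
Hence $\Gamma$ contains the $K$-points of all root subgroups. If $G$ is simple
and simply connected these generate $G(K)$, and the last assertion follows.

In general, let $TU$ be a Borel subgroup, with $T$ a maximal torus. By
properness of the flag variety, $G(K)=U(K)T(K)G(R_D)$. So
$g_D(P)\in\Gamma\,\lambda_D(\pi_D)\,G(R_D)$, where $\pi_D$ is a uniformizer and
$\lambda_D$ is a cocharacter of $T$, which we take to be zero for almost all
$D$. The divisor $\sum\lambda_D D$ defines a framed $T$-bundle on $X$ with
positions $\lambda_D(\pi_D)$. We let $Q$ be the induced $G$-bundle.
\end{proof}

Degrees of sheaves on big open sets are taken with respect to $H$. A subsheaf
of $\ad P$ is called \textit{parabolic} if its general fiber is a proper
parabolic subalgebra. Ramanathan's notion of stability \cite{Ra} then reads as
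follows: $P$ is \textit{slope-stable} if every parabolic subsheaf of $\ad P$
has negative degree. In that case $\ad P$ is a slope-semistable sheaf of degree
zero \cite{Ram-R}.

Finally, we list what is needed from \cite{G-S}. We only use it for semisimple
groups. The invariants $\tau$ are then the Chern classes of the adjoint sheaf.

\begin{theorem}[G\'omez--Sols]
\label{gs}
The semistable principal $G$-sheaves with invariants $\tau$ have a projective
coarse moduli space $\fM^\tau_G$. It is a good quotient, by a projective linear
group, of a scheme of finite type over which a tautological family exists
\'etale locally, and the quotient is geometric on the stable locus. A principal
sheaf whose underlying rational bundle is slope-stable is stable. The adjoint
sheaf of a semistable principal sheaf is slope-semistable.
\end{theorem}

As usual for a projective good quotient, it follows that a family of semistable
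principal sheaves over a punctured smooth curve extends across the puncture,
after a finite base change.

\section{Construction of the graft}

\begin{construction}
\label{graft}
Let $P$ be a $G$-bundle on a smooth variety $Y$. Let $s$ and $t$ be sections of
line bundles $A$ and $B$ such that $\Sigma=\{s=t=0\}$ has codimension at least
two, and let $w$ be a minimal section of $\ad P\otimes AB$. On $\{st\neq0\}$
the quotient $w/st$ is a nilpotent section of $\ad P$, so $\exp(w/st)$ is an
automorphism of $P$ there.

Glue $P|_{s\neq0}$ and $P|_{t\neq0}$ by identifying a point $p$ of the second
with the point $\exp(w/st)(p)$ of the first. The resulting bundle $P'$ on
$Y\setminus\Sigma$ is the \textit{graft} of $P$ by $(w,s,t)$. A generic section
of $P$ gives one of $P'$ by means of the chart $\{s\neq0\}$.
\end{construction}

\begin{lemma}
\label{extends}
The graft extends to a $G$-bundle on $Y\setminus\{s=t=w=0\}$.
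\end{lemma}

\begin{proof}
By Hartogs' property, an extension across $\Sigma$ is unique up to unique
isomorphism. So by descent it is enough to find one \'etale locally near a point
of $\Sigma$ where $w\neq0$. The orbit map $G\to\Ad(G)e$ is smooth and
surjective. We can therefore trivialize $P$, $A$ and $B$ \'etale locally in
such a way that $w=e$. The transition function is then the image, under the
homomorphism $\SL(2)\to G$ attached to $e$, of
\begin{equation}
\label{factor}
\begin{pmatrix}1&1/st\\0&1\end{pmatrix}
=\begin{pmatrix}1/s&0\\t&s\end{pmatrix}
\begin{pmatrix}s&1/t\\-t&0\end{pmatrix}.
\end{equation}
The first factor is regular where $s\neq0$, and the second where $t\neq0$.
Hence the graft is trivial on the complement of $\Sigma$ in this neighborhood,
and it extends.
\end{proof}

\begin{lemma}
\label{positions}
Let $Y$ be a big open subset of $X$ and let $P$ be framed. Write
$w/st=u\in\fg(K)$. Then
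$$
g_D(P')=\begin{cases}
\exp(u)\,g_D(P)&\text{if $D$ is a component of $\dv s$,}\\
g_D(P)&\text{otherwise.}
\end{cases}
$$
If $u$ is regular at $D$ as a section of $\ad P$, then
$\exp(u)g_D(P)=g_D(P)$.
\end{lemma}

\begin{proof}
If $s$ does not vanish on $D$, the generic point of $D$ lies in the first
chart, where nothing has changed. Otherwise it lies in the second chart, and a
section $\phi g$ of that chart is identified with $\phi\exp(u)g$. If $u$ is
regular at $D$, then $\exp(u)$ is an automorphism of $P$ over $R_D$, which gives
the last assertion.
\end{proof}

\begin{lemma}
\label{chern}
Let $G$ be simple and simply connected, and let $Y=X$. Assume that $(s,t)$
vanishes transversally and that $w$ has no zero on $\Sigma$, so that $P'$ is a
bundle on $X$. Then
$$
c_2(P')=c_2(P)+c_1(A)\,c_1(B).
$$
\end{lemma}

\begin{proof}
The grafts by $(\varepsilon w,s,t)$, for $0\leq\varepsilon\leq1$, form a
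homotopy from $P$ to $P'$ over $X\setminus\Sigma$. This homotopy lifts
$c_2(P')-c_2(P)$ to a class $\delta\in H^4(X,X\setminus\Sigma;\ZZ)$, and the
lift is compatible with restriction. By the Thom isomorphism, $\delta$ is
determined by its values on small balls transversal to $\Sigma$. On such a ball,
$(P,w,s,t)$ is holomorphically isomorphic to the trivial bundle with $w=e$ and
with coordinates $s$, $t$. These data are induced from $\SL(2)$. So
$\delta=\mu[\Sigma]$ for an integer $\mu$ which is the same in all cases.

To find $\mu$, take $X=\PP^2$ and the $\SL(2)$-bundle $\SO(-1)\oplus\SO(1)$.
Let $s$, $t$ be independent linear forms, and let $w$ be the unit section of
$\mathcal{H}om(\SO(1),\SO(-1))(2)$. The subbundle $\SO(-1)$ is preserved by the
gluing. By (\ref{factor}), its map to the graft $E'$ is given locally by
$(s,-t)$. Thus $c_2(E'(1))=1$ and $c_2(E')=0$. Since the original bundle has
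$c_2=-1$, we get $\mu=1$.
\end{proof}

\section{Construction of the families}

In this section we write $d=d(G)$.

\begin{definition}
A family $(S,\SU,\SP)$ is \textit{good} if
\begin{enumerate}
\item $S$ is an affine open subset of an affine space,
\item a section of $\SP$ is given over an open set which meets every fiber
$\SU_z$, so that all members are framed,
\item $X\setminus\SU_z$ has codimension greater than $d$ for general $z$.
\end{enumerate}
\end{definition}

A framed bundle on $X$ is a good family over a point. For any good family,
condition (1) implies that every line bundle on $\SU$ comes from $X$. It also
implies that, if $F$ is a vector bundle on $\SU$, then $F(j)$ is generated by
finitely many sections for large $j$: extend $F$ to a coherent sheaf on
$X\times S$ and apply Serre's theorem.

A line in the generic fiber of $F$ is spanned by a section of $F\otimes L_1$
without zeros in codimension one, for some line bundle $L_1$ on $X$. We call it
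the \textit{primitive section} of that line. It is non-zero wherever the line
extends to a subbundle of $F$.

The next lemma is the source of the number $d(G)$. It shows that suitable
multiples of a long element can be deformed to minimal sections with a small
zero locus.

\begin{lemma}
\label{moving}
Let $(S,\SU,\SP)$ be a good family and $u\in\fg(K)$ a long element. There are a
line bundle $L$ on $X$ and a section $w_0$ of $\ad\SP\otimes L$ with the
following properties.
\begin{enumerate}
\item On each member, $w_0=c\,u$ for a non-zero rational section $c$ of $L$.
\item Let $M'$ be any line bundle on $X$ and $M=M'(i)$, with $i$ large. Then
there are a finite dimensional vector space $V$ and a minimal section $w$ of
$\ad\SP\otimes LM^2$ on $\SU\times V$, whose zero locus has codimension at least
$d-1$, such that for each $a\in H^0(X,M)$ we have $a^2w_0=w(v)$ for some
$v\in V$.
\item If $G$ is simple and simply connected, then $L$ is a square.
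\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fg_1$ be the simple ideal with $u\in\fg_1(K)$. All primitive sections
below come from lines which, in terms of the frame, are defined over $K$. Such a
line is a subbundle near the generic point of each $\SU_z$. So these sections do
not vanish identically on any member, and (1) will be clear in each case.

If $\fg_1$ is of type $A$ or $C$, then $G$ acts on the projective space of its
standard representation. The associated projective bundle on the smooth variety
$\SU$ has a rational section, so it is the projectivization of a vector bundle
$E$. For $G=\SL(r)$ or $\Sp(2m)$ we take for $E$ the standard associated bundle.

\medskip
\noindent\textit{Type $C_m$.}
Here $\SP(\fg_1)=\Sym^2E\otimes N$ for a line bundle $N$, which is trivial if
$G=\Sp(2m)$, and the cone $\SN$ consists of the squares. The element $u$ spans
the square of a line in the generic fiber of $E$. Let $y\in H^0(E\otimes L_1)$
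be the primitive section of this line, and put
$$
L=NL_1^2,\qquad w_0=y^2 .
$$
Choose a finite dimensional space $V$ of sections which generates
$E\otimes L_1M$ and contains $H^0(M)\,y$. Let $w(v)=v^2$. Then $w(ay)=a^2w_0$.
The evaluation map from $\SU\times V$ to the total space of $E\otimes L_1M$ is
smooth, so the zero locus of $w$ has codimension $2m$.

\medskip
\noindent\textit{Type $A_{r-1}$, $r\geq3$.}
Here $\SP(\fg_1)$ is the bundle of traceless endomorphisms of $E$, and $\SN$
consists of the tensors $v\otimes\xi$ with $\xi(v)=0$. Write $u=v\otimes\xi$
over $K$. If $\eta$ is a covector with $\eta(v)=1$, the two-form
$\omega=\eta\wedge\xi$ satisfies $u=v\otimes\omega(v,\cdot)$. Let
$y\in H^0(E\otimes L_1)$ and
$\omega_1\in H^0(\bigwedge^2E^\vee\otimes L_2)$ be the primitive sections of
the lines spanned by $v$ and $\omega$.

Take $j$ large and multiply $\omega_1$ by a non-zero element of
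$H^0(X,L_2^{-1}(2j))$. We obtain a section $\omega_0$ of
$\bigwedge^2E^\vee(2j)$, which lies in a finite dimensional space $V_2$ of
sections generating this bundle. Put
$$
L=L_1^2(2j),\qquad w_0=y\otimes\omega_0(y,\cdot).
$$
Choose a finite dimensional space $V_1$ which generates $E\otimes L_1M$ and
contains $H^0(M)\,y$. On $V=V_1\oplus V_2$ define
$w(v,\omega)=v\otimes\omega(v,\cdot)$. This section is minimal because $\omega$
is alternating, and $w(ay,\omega_0)=a^2w_0$. Its zero locus is the union of
$\{v=0\}$, of codimension $r$, and $\{v\neq0,\ \omega(v,\cdot)=0\}$, of
codimension $r-1$.

\medskip
\noindent\textit{The other types.}
Now every long root lies in a subsystem of type $A_2$ formed by long roots.
In the corresponding $\mathfrak{sl}_3$ we find a root vector $e'$, independent
of $e$, such that $\CC e+\CC e'\subset\SN$. If $u=\Ad(g)(fe)$, put
$u'=\Ad(g)e'$. Let $y\in H^0(\ad\SP\otimes L_1)$ and
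$y'\in H^0(\ad\SP\otimes L_2)$ be the primitive sections of the lines spanned
by $u$ and $u'$. Take $j$ so large that $L_1^{-1}(2j)$ has a non-zero section
$h$, and put
$$
L=\SO_X(2j),\qquad w_0=hy .
$$
Let $V=H^0(X,LM^2L_1^{-1})\oplus H^0(X,LM^2L_2^{-1})$, and define
$w(b,b')=by+b'y'$. This section is minimal, and $w(a^2h,0)=a^2w_0$.

For large $i$ both line bundles in the definition of $V$ are globally
generated. Over the open subset of $\SU$ where $y$ and $y'$ are independent,
$w=0$ imposes two independent conditions on $V$. Over the points where they are
dependent and $y\neq0$, a set of codimension at least one, it imposes one
condition. The set $\{y=0\}$ has codimension at least two. So the zero locus of
$w$ has codimension at least two.

\medskip
In each case (3) is seen from the formula for $L$.
\end{proof}

\begin{construction}[Universal graft]
\label{universal}
Keep the notation of lemma \ref{moving}, and write $LM^2=AB$ with $A$ and $B$
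very ample. Let $W=H^0(X,A)\oplus H^0(X,B)$. On $\SU\times V\times W$ we have
the pullback of $\SP$, the section $w$, and tautological sections $s$ and $t$.
By lemma \ref{extends}, the graft is a $G$-bundle outside
$$
Z=\{s=t=w=0\}.
$$
Let $S'\subset S\times V\times W$ be the open set over which $s$ and $t$ are
non-zero and have no common component. Over $S'$ the graft is a family of framed
rational bundles. Its member at $(z,v,s,t)$ is the graft of $\SP_z$ by
$(w(v),s,t)$.

Since $A$ and $B$ are globally generated, $Z$ has codimension two in the zero
locus of $w$. So it has codimension at least $d+1$, and the same is true in a
general fiber. Replacing $S'$ by an affine open subset, which can be chosen to
contain any given finite set, we obtain a good family.

There is a vector $v$ with $w(v)=0$ (take $a=0$), and the corresponding graft
does not change the rational bundle. Hence any finite set of members of the old
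family can be retained in the new one, together with their frames.
\end{construction}

\begin{proposition}
\label{onemove}
Let $P$ be a member of a good family and $(D,u)$ a move. Apply lemma
\ref{moving} to $u$, and fix a line bundle $M'$. There is an integer $j>0$ such
that, for all large $i$, the universal graft with
$$
M=M'(i),\qquad A=\SO_X(j),\qquad B=LM^2(-j)
$$
has a member whose positions are obtained from those of $P$ by the move
$(D,u)$.
\end{proposition}

\begin{proof}
On the member $P$ we have $w_0=cu$. Choose an integer $m\geq1$ such that
$m-\ord_Dc$ is even and non-negative. For large $j$ there is a section $s$ of
$A=\SO_X(j)$ with
$$
\dv s=mD+D',
$$
where $D'$ is effective and does not contain $D$.

By weak approximation for finitely many discrete valuations of $K$, there is a
function $f\in K^*$ such that
\begin{enumerate}
\item[(a)] $\ord_Df=0$, and $(f-1)u$ is regular at $D$ as a section of $\ad P$,
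\item[(b)] for each component $F$ of $D'$, the section $fu$ of $\ad P$ is
regular at $F$, and $\ord_F(fs/c)$ is even and non-negative.
\end{enumerate}
Indeed, (a) holds if $f$ is close to $1$ at $D$, and (b) holds if $\ord_Ff$ is
large and has the right parity. By the choice of $m$, the order of $fs/c$ at $D$
is also even and non-negative. Therefore
$$
\dv(fs/c)=2E_1+E_2,
$$
where $E_1$ is effective and supported on $\dv s$, and $E_2$ has no component in
common with $\dv s$. Let $E_2^+$ be the positive part of $E_2$.

For large $i$ the line bundles $M(-E_1-E_2^+)$ and $B$ are very ample. So there
is a section $a$ of $M$ with $\dv a=E_1+E_2^++E_3$, where $E_3$ is effective and
has no component in common with $\dv s$. Put
$$
t=\frac{a^2c}{fs}.
$$
The divisor of $t$ is $2E_2^+-E_2+2E_3$. Hence $t$ is a regular section of $B$,
and it has no component in common with $s$.

Choose $v\in V$ with $w(v)=a^2w_0$. The graft of $P$ by $(w(v),s,t)$ is a member
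of the universal graft, and $w(v)/st=fu$. We apply lemma \ref{positions}. The
positions outside $\dv s$ do not change, and by (b) neither do those at the
components of $D'$. By (a), the new position at $D$ is
$$
\exp(fu)\,g_D(P)=\exp(u)\exp\big((f-1)u\big)\,g_D(P)=\exp(u)\,g_D(P).
\qedhere
$$
\end{proof}

\begin{theorem}
\label{families}
\begin{enumerate}
\item Every generically trivial rational bundle is a member of a good family.
\item Let $G$ be simple and simply connected, and $n\leq d(G)$. Let $Q$ be a
generically trivial bundle on $X$, and let $P_1,\ldots,P_l$ be generically
trivial rational bundles. For every large $k$ there is a good family having all
the $P_\nu$ as members, and whose general member is a bundle on $X$ with
$c_2=c_2(Q)+kH^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Choose a frame of the given bundle, and take $Q$ and a sequence of moves as
in lemma \ref{moves}. Start with $Q$ as a good family over a point, and apply
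proposition \ref{onemove} once for each move. The last family has a member with
the required positions, and the positions determine the rational bundle.

(2) Choose frames. By lemma \ref{moves}, each $P_\nu$ is reached from $Q$ by
finitely many moves. Carry out these $l$ sequences one after the other,
retaining at every step $Q$ and the members already obtained. This gives a good
family containing all the $P_\nu$. Since $n\leq d$, the general member of every
good family is a bundle on $X$.

At each step $L$ is a square, so we can choose $M'$ with $LM'^2=\SO_X$. Then
$A=\SO_X(j)$ and $B=\SO_X(2i-j)$. For a general point of the new parameter
space, $(s,t)$ vanishes transversally by Bertini's theorem, and $s$, $t$, $w$
have no common zero. By lemma \ref{chern}, the class $c_2$ of the general member
increases by $j(2i-j)H^2$. So we arrive at $c_2(Q)+k_0H^2$ for some $k_0$.

Now apply construction \ref{universal} once more, with any long element and with
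$A=\SO_X(1)$, $B=\SO_X(2i-1)$, retaining the $P_\nu$. This adds to $k_0$ any
sufficiently large odd number. Doing it twice, we add any sufficiently large
even number.
\end{proof}

\section{Construction of stable bundles}

The degrees of the loci $X\setminus\SU_z$ are not constant in our families, and
the adjoint sheaves of the members need not form a flat family. We therefore
check directly that stability passes to the general member.

\begin{lemma}
\label{open}
If a family of rational bundles has a slope-stable member, then its general
member is slope-stable.
\end{lemma}

\begin{proof}
Let $\SP_{z_0}$ be slope-stable. Extend $\ad\SP$ to a coherent sheaf $\SE$ on
$X\times S$, and let $S_0$ be a dense open set over which $\SE$ is flat. The
saturated subsheaves of $\ad\SP_z$ of non-negative degree correspond to the
torsion free quotients of $\SE_z$ of non-positive degree. By Grothendieck's
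boundedness lemma \cite[Lemma 1.7.9]{H-L}, for $z\in S_0$ these are parametrized
by a subscheme of finite type of the relative Quot scheme. Those which
correspond to parabolic subsheaves form a constructible subset.

Suppose that this subset dominates $S$. Then there are a smooth pointed curve
$(\Delta,0)$, a morphism $\Delta\to S$ sending $0$ to $z_0$, and a family of
parabolic subsheaves of non-negative degree over $\Delta\setminus0$. Pull $\SP$
back to $\Delta$, and extend this family to a saturated subsheaf
$\SF\subset\ad\SP$, say of rank $\rho$.

At the generic point of the fiber over $0$, the sheaf $\SF$ is a subbundle. Its
fiber there is a proper parabolic subalgebra, because the parabolic subalgebras
of dimension $\rho$ form a closed subset of the Grassmannian. The line bundle
$\det\SF$ extends to $X\times\Delta$, so its degree on the fibers is constant and
non-negative. Its map to $\bigwedge^\rho\ad\SP$ does not vanish identically on
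the fiber over $0$. Hence the saturated parabolic subsheaf induced in
$\ad\SP_{z_0}$ has non-negative degree, a contradiction.
\end{proof}

Theorem \ref{families}(1) and lemma \ref{open} prove theorem \ref{density}.

\begin{lemma}
\label{seed}
Let $G$ be simple and simply connected. On $X$, of any dimension, there is a
slope-stable generically trivial rational $G$-bundle.
\end{lemma}

\begin{proof}
Let $C$ be a smooth complete intersection curve of genus at least two, cut out by
divisors in a multiple of $|H|$. It carries a stable $G$-bundle $R$ \cite{Ra},
which is generically trivial \cite{D-S}. Choose a frame of $R$. Let $s$ be a
section of some $\SO_X(j)$, $j>0$, which is not identically zero on $C$ and
vanishes at all the points where the position of $R$ is non-trivial.

The group $G(\CC(C))$ is generated by its root subgroups. By weak approximation
in $\CC(C)$, there is a product of root elements $g=\prod x_{\alpha_i}(f_i)$
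which represents the position of $R$ at every zero of $s$ on $C$. Choose a
section $t$ of some $\SO_X(j')$ which is non-zero at these points and vanishes at
the remaining poles of the $f_i$. Then $R$ is obtained by gluing the trivial
bundles on $C\cap\{s\neq0\}$ and $C\cap\{t\neq0\}$ with $g$. Lift the $f_i$ to
regular functions on the affine variety $\{st\neq0\}\subset X$. The lifted product
defines a generically trivial bundle $P$ outside $\{s=t=0\}$, with $P|_C=R$. The
set $\{s=t=0\}$ misses $C$, so it contains no divisor.

Suppose that $\ad P$ has a saturated parabolic subsheaf of non-negative degree.
Restrict it to a one-parameter family of general complete intersection curves
tending to $C$. The argument in the last paragraph of the proof of lemma
\ref{open} produces a parabolic subsheaf of $\ad R$ of non-negative degree.
This contradicts the stability of $R$.
\end{proof}

\begin{proof}[Proof of corollary \ref{existence}]
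We use two facts from \cite{B-P}. On a smooth projective threefold, a
topological vector bundle of rank three with Chern classes $(0,c_2,c_3)$ exists
if and only if $c_3\equiv c_2\cdot K_X$ modulo $2$, and one of rank two with
classes $(0,c_2)$ exists if and only if $c_2\cdot K_X$ is even. Such a bundle has
an algebraic structure if its Chern classes are algebraic.

Assume (2). There is an algebraic vector bundle with $c_1=0$ and $c_2=\gamma$,
of rank two if $G$ is of type $C_m$ and of rank three otherwise. After twisting
by an element of $\operatorname{Pic}^0X$, its determinant is trivial. Extend its
structure group by the homomorphism $\SL(2)\to G$ or $\SL(3)\to G$ given by long
roots. We obtain a generically trivial bundle $Q$ with $c_2(Q)=\gamma$. Apply
theorem \ref{families}(2) to $Q$ and to the rational bundle of lemma \ref{seed}.
By lemma \ref{open} the general member is slope-stable, which proves (1).

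Conversely, a generically trivial bundle reduces to a Borel subgroup outside a
closed set of codimension at least two. There its class $c_2$ is an integral
combination of products of divisor classes. On $X$ it differs from that
combination by a class supported in codimension two, so it is algebraic. In type
$C_m$ the standard associated vector bundle has $c_1=c_3=0$, and then
$c_2\cdot K_X$ is even by the congruence above, which holds in all ranks.
Finally, $H^2\cdot K_X$ is even by adjunction.
\end{proof}

\section{Construction of the component}

From now on $G$ is semisimple. We must show that the limits found above are the
ones which the moduli space selects. The argument is Langton's \cite{La}, applied
to the adjoint bundle.

\begin{lemma}
\label{separated}
Let $\SP$ and $\SP'$ be families of rational bundles over a smooth pointed curve
$(\Delta,0)$, isomorphic over $\Delta\setminus0$. Assume that $\SP_0$ is
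slope-stable and that $\ad\SP'_0$ is slope-semistable. Then
$\SP_0\cong\SP'_0$.
\end{lemma}

\begin{proof}
We work on the intersection of the two domains. Let $\pi$ be a local parameter at
$0$, and identify $E=\ad\SP$ with $E'=\ad\SP'$ where $\pi\neq0$. Define finite
increasing filtrations
$$
F_i=\operatorname{im}\big(E\cap\pi^{-i}E'\to E/\pi E\big),\qquad
F'_i=\operatorname{im}\big(E'\cap\pi^{-i}E\to E'/\pi E'\big).
$$
Multiplication by $\pi^i$ gives an isomorphism
$$
F_i/F_{i-1}
=\frac{E\cap\pi^{-i}E'}{(\pi E\cap\pi^{-i}E')+(E\cap\pi^{1-i}E')}
\;\cong\;F'_{-i}/F'_{-i-1}.
$$
Both special fibers have degree zero, so summation by parts gives
$$
\sum_i\deg F_i=-\sum_i i\deg(F_i/F_{i-1})=-\sum_i\deg F'_i .
$$
By semistability all the numbers $\deg F_i$ and $\deg F_i'$ are non-positive.
Hence they are all zero.

Consider the local ring at the generic point of the special fiber, and pass to
the completion of its strict henselization. There both bundles are trivial. By
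the Cartan decomposition, in suitable trivializations the isomorphism is
$\lambda(\pi)$ for a cocharacter $\lambda$ of $G$. The generic fiber of $F_0$ is
then the parabolic subalgebra defined by $\lambda$ or by $\lambda^{-1}$. Since
$\deg F_0=0$ and $\SP_0$ is slope-stable, this subalgebra is not proper. As $G$ is
semisimple, $\lambda$ is trivial. So the isomorphism is regular in codimension
one, and by Hartogs' property it extends to the special fiber.
\end{proof}

\begin{proposition}
\label{component}
Consider a family whose general member is a bundle on $X$, and which has a
slope-stable member. There is an irreducible component $\fN$ of a moduli space
$\fM^\tau_G$ such that every slope-stable member underlies a point of $\fN$. The
general point of $\fN$ is a slope-stable bundle on $X$, of the same topological
type as the general member.
\end{proposition}

\begin{proof}
By lemma \ref{open} there is a dense open set $S^\circ\subset S$ over which the
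members are slope-stable bundles on $X$. They define a morphism
$S^\circ\to\fM^\tau_G$. Let $\fN$ be an irreducible component containing its
image.

Let $\SP_z$ be a slope-stable member. Choose a smooth pointed curve $(\Delta,0)$
mapping to $(S,z)$, with $\Delta\setminus0$ mapping to $S^\circ$. After a finite
base change, the family over $\Delta\setminus0$ extends to a family of semistable
principal sheaves over $\Delta$. Its special member defines a point of the closed
set $\fN$. By theorem \ref{gs} and lemma \ref{separated}, the rational bundle
underlying it is $\SP_z$.

Finally, take a point in the image of $S^\circ$. It is stable, so by theorem
\ref{gs} it belongs to an irreducible family of principal sheaves which dominates
$\fN$. Being a bundle on $X$ is an open condition, and the topological type is
constant on the locus where it holds. Lemma \ref{open} gives the remaining
assertion.
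\end{proof}

\begin{proof}[Proof of theorem \ref{irreducibility}]
Let $Z_1,\ldots,Z_l$ be the parameter spaces of the given families. We discard
those without a slope-stable member, and we add the bundle of lemma \ref{seed} as
a family over a point. By lemma \ref{open}, each $Z_\nu$ has a dense open subset
of slope-stable members.

There are only countably many invariants $\tau$. So there is a countable
algebraically closed subfield $\Bbbk\subset\CC$ over which the following are all
defined: $X$ and $H$, the given families and these open subsets, and the spaces
$\fM^\tau_G$ together with their presentations in theorem \ref{gs}. Choose a point
$z_\nu\in Z_\nu(\CC)$ lying over the generic point of the $\Bbbk$-model of
$Z_\nu$, and let $P_\nu$ be the corresponding member. It is slope-stable.

Apply theorem \ref{families}(2) to $Q$ and $P_1,\ldots,P_l$, and then proposition
\ref{component}. For every large $k$ we obtain a component $\fN$ which satisfies
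(1) and contains, for each $\nu$, a stable principal sheaf with underlying
rational bundle $P_\nu$. The component $\fN$ is defined over $\Bbbk$.

Fix $\nu$. The point $z_\nu$, this principal sheaf, and the isomorphism of its
rational bundle with $P_\nu$ are defined over a finitely generated
$\Bbbk$-subalgebra of $\CC$. Spreading out and extending scalars to $\CC$, we
obtain an irreducible variety $Y$ dominating $Z_\nu$ and a family of stable
principal sheaves over $Y$. Its classifying morphism takes values in $\fN$, and
its underlying family of rational bundles is the pullback of the given one.

Now let $z$ be any point of $Z_\nu$ whose member is slope-stable. Since $Y$
dominates $Z_\nu$, there is a smooth pointed curve $(\Delta,0)$ mapping to
$(Z_\nu,z)$ such that $\Delta\setminus0$ lifts to $Y$. After a finite base change,
extend the family of principal sheaves across $0$. The limit is a point of $\fN$,
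and by lemma \ref{separated} its underlying rational bundle is the member at $z$.
This proves (2).
\end{proof}

\begin{remark}
The base of a good family is open in an affine space, so any finite subset of it
lies on a rational curve which meets $S^\circ$. Hence, if only finitely many
slope-stable rational bundles are given in theorem \ref{irreducibility}, the
corresponding points of $\fN$ can be chosen in the image of a single morphism
$\PP^1\to\fN$. This holds even if $X$ contains no rational curve.
\end{remark}

\section{Comparison with other dimensions}
\label{secexamples}

On a surface, and for large $c_2$, every stable torsion free sheaf is itself a
limit of vector bundles \cite{G-L,OG}. The first example shows why on a threefold
one has to let the torsion free extension change, and it displays the construction
in the simplest case. The second concerns the bound $n\leq d(G)$.

\subsection*{Example 1}
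A reflexive sheaf of rank two on a threefold has $c_3>0$ unless it is locally
free \cite{Ha}, while a rank two bundle has $c_3=0$. So a singular reflexive sheaf
of rank two is never a flat limit of bundles. By theorem \ref{density} it is
always the double dual of one.

For instance, on $\PP^3$ let $s$ and $t$ be general linear forms and $f$ a general
quadric. The graft of the trivial $\SL(2)$-bundle by $(fe,s,t)$ is the reflexive
sheaf
$$
0\longrightarrow\SO\longrightarrow F\longrightarrow I_{\{s=t=0\}}
\longrightarrow0
$$
with extension class $f$. It has $c_2=1$ and is singular at the two points
$f=s=t=0$. Write
$$
\frac{f}{s\,t}=\frac{f^2}{(fs)\,t}.
$$
Choose a general quadric $g$ and a general cubic $h$, identify
$\mathfrak{sl}_2$ with $\Sym^2\CC^2$, and consider the grafts by
$$
\big((f,\lambda g)^2,\; fs+\lambda h,\; t\big),\qquad\lambda\in\CC .
$$
For $\lambda=0$ we recover $F$ on a big open set. For $\lambda\neq0$ the common
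zeros are those of $f$, $g$, $h$ and $t$, so there are none, and we get a vector
bundle with $c_2=3$. In the limit the two additional units of $c_2$ are
concentrated on the conic $f=t=0$.

\subsection*{Example 2}
By lemmas \ref{seed} and \ref{open}, if every generically trivial rational
$G$-bundle on $\PP^n$ is a limit of bundles, then $\PP^n$ carries a slope-stable
$G$-bundle. Thus, raising $d(\Sp(2m))$ by one, or $d(\SL(r))$ by two for
$r\geq3$, would produce stable vector bundles of rank $n-2$ on $\PP^n$. In
characteristic zero we know of such bundles only for $n=4$ \cite{H-M} and $n=5$
\cite{Ho}. For the orthogonal and exceptional groups there is no reason to expect
that the value $3$ is optimal. To improve it, it would suffice to improve the
codimension in lemma \ref{moving}, since the rest of the argument does not depend
on the value of $d$.

\end{document}
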